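\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Cal}{\mathcal}

\begin{document}

\title[The Greenfield-Wallach and Katok conjectures]{On the Greenfield-Wallach and Katok conjectures in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Let $X$ be a smooth vector field on a closed, connected, orientable manifold $M$ of dimension $n\ge2$. It is called \emph{cohomology free (CF)} if for every $f\in C^\infty(M)$ the \emph{cohomological equation}
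\begin{equation}\label{eq:CE}
Xu=f-c
\end{equation}
has a solution $u\in C^\infty(M)$, $c\in\C$. A.~Katok conjectured that, up to smooth conjugacy, constant Diophantine vector fields on tori are the only examples \cite{Hu}, \cite{Ka}. Greenfield and Wallach \cite{GW} had made the same prediction for globally hypoelliptic vector fields. The two classes of vector fields coincide \cite{CC}, \cite{Fo}.

The conjecture was settled for surfaces in \cite{GW}. In dimension $3$ it is due to Forni \cite{Fo}, Kocsard \cite{Ko} and Matsumoto \cite{Mat}. Their proofs use the fibration theorem of F.~and J.~Rodriguez Hertz \cite{RH} and Taubes' solution of the Weinstein conjecture \cite{Ta}. In higher dimensions it is known for homogeneous flows \cite{FF}, \cite{FFR}. Sandfeldt \cite{Sa} proved it on nilmanifolds and when the first Betti number satisfies $\beta_1(M)\ge n-1$. Uniqueness of the invariant distribution alone does not force $M$ to be a torus \cite{AFK}.

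Our first two theorems make no assumption on the dimension, on the topology of $M$, or on any algebraic structure. For $\kappa\ge1$ let $\Cal G^\kappa$ be the Gevrey class of order $\kappa$, so that $\Cal G^1$ is the real analytic class. We say that $X$ is \emph{(CF) in $\Cal G^\kappa$} if it is of class $\Cal G^\kappa$ and \eqref{eq:CE} has a solution in $\Cal G^\kappa$ for every $f\in\Cal G^\kappa$.

\begin{theorem}\label{thm:A}
The Katok conjecture holds in every dimension in the real analytic category and in every Gevrey category. That is, if $M$ is real analytic and $X$ is (CF) in $\Cal G^\kappa$, $\kappa\ge1$, then $X$ is conjugate by a $\Cal G^\kappa$ diffeomorphism to a constant vector field $\alpha$ on $\T^n$, and
\begin{equation}\label{eq:arith}
\inf_{k\in\Z^n\setminus\{0\}}|k\cdot\alpha|\,e^{\varepsilon|k|^{1/\kappa}}>0\qquad\text{for all }\varepsilon>0 .
\end{equation}
\end{theorem}

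For constant vector fields, Fourier series show that \eqref{eq:arith} is equivalent to the (CF) property in $\Cal G^\kappa$ (compare \cite{Gr}). The theorem is therefore a complete classification.

For a smooth (CF) vector field, let $s_X(r)$ be the least integer $s\ge r$ such that the zero-average solution of \eqref{eq:CE} satisfies $\|u\|_{C^r}\le C_r\|f\|_{C^s}$. It is always finite. The vector field is \emph{tame} if $s_X(r)-r$ is bounded, as it is in the Diophantine examples.

\begin{theorem}\label{thm:B}
Let $X$ be a smooth (CF) vector field. If $X$ is tame, or more generally if
\begin{equation}\label{eq:loss}
\liminf_{r\to\infty}s_X(r)/r=1,
\end{equation}
then $X$ is smoothly conjugate to a constant Diophantine vector field on $\T^n$.
\end{theorem}

The third theorem requires no hypothesis on the loss of derivatives.

\begin{theorem}\label{thm:C}
Every smooth (CF) flow has zero topological entropy. If $\beta_1(M)\ge n-2$, it is smoothly conjugate to a Diophantine linear flow on $\T^n$. In particular, the Greenfield-Wallach and Katok conjectures hold on every $4$-manifold which does not have the rational homology of $S^1\times S^3$.
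\end{theorem}

We do not prove the $C^\infty$ conjecture in full. Theorem \ref{thm:B} shows that it is equivalent to the estimate \eqref{eq:loss}. On the other hand, Theorems \ref{thm:A} and \ref{thm:B} do not use the Weinstein conjecture, so they answer Problem 1 of \cite{Fo} for analytic, Gevrey and tame (CF) vector fields.

The proof of Theorems \ref{thm:A} and \ref{thm:B} has three steps. In \S\ref{sec:growth} we solve \eqref{eq:CE} with a wave packet as right-hand side, and deduce that the derivative of the flow transverse to $X$ is bounded, or grows subpolynomially. This is a quantitative version of propagation of singularities \cite{DH}, tested on a functional which resembles the periodic cycle functionals of \cite{KK}. In \S\ref{sec:time} we remove the shear along the orbits by a time change. The model for this step is Carri\`ere's classification of Riemannian flows \cite{Ca}. In \S\ref{sec:proof} we construct approximate eigenfunctions, in the spirit of the link between low complexity and discrete spectrum \cite{Fe}, and show that they all come from the torus factor of \cite{RH}. Theorem \ref{thm:C} is proved in \S\ref{sec:large}, by extending the construction of commuting vector fields in \cite[\S5.1]{Fo} to surface bundles.

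\section{Cohomology-free vector fields}

\noindent We treat together the \emph{smooth case}, in which $X$ is (CF) in the class $\Cal E=C^\infty$, and the \emph{Gevrey case}, in which it is (CF) in $\Cal E=\Cal G^\kappa$. In the smooth case we choose an analytic structure on $M$ and put $\kappa=1$ in all formulas. The flow of $X$ is denoted by $\phi_t$. It is of class $\Cal E$ (see \cite{Kom} for the Gevrey case). Positive constants $C$, $c$ depend only on $M$, $X$ and $\kappa$ unless otherwise indicated.

Embed $M$ analytically in $\R^N$. Let $\Pi:\Cal U\to M$ be the nearest point projection on a thin closed tubular neighborhood; it is analytic. We set
$$
|u|_j=\sup_{\Cal U}\|D^j(u\circ\Pi)\|,\qquad \|u\|_r=\max_{j\le r}|u|_j,\qquad \|u\|_{(h)}=\sup_{j\ge0}\frac{|u|_j}{h^j\,j!^\kappa}.
$$
Thus $u\in\Cal G^\kappa$ if and only if $\|u\|_{(h)}<\infty$ for some $h>0$.

\begin{proposition}\label{prop:green}
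The flow preserves a volume form $\omega$ of total mass $1$, and is uniquely ergodic and minimal. For $f\in\Cal E$, equation \eqref{eq:CE} has a unique zero-average solution $u=Gf$, and $c=\int f\omega$. In the smooth case $s_X(r)<\infty$ for all $r$. In the Gevrey case, for every $h$ there are $h'$ and $C_h$ such that $\|Gf\|_{(h')}\le C_h\|f\|_{(h)}$.
\end{proposition}

\begin{proof}
By \eqref{eq:CE}, ergodic averages of functions in $\Cal E$ converge uniformly to constants. Since $\Cal E$ is dense in $C^0(M)$, the flow is uniquely ergodic. If $Xu=\operatorname{div}X-c$, then $X$ has constant divergence $c$ with respect to $e^{-u}\mathrm{vol}$. Hence $c=0$ and this volume is invariant. Minimality and uniqueness follow.

In the smooth case $G$ is continuous by the closed graph theorem. In the Gevrey case, the Banach space $\{\|f\|_{(h)}<\infty\}$ is the union of the sets $\{\|Gf\|_{(i)}\le i\}$, $i\ge1$. These are closed by the Arzel\`a-Ascoli theorem, so one of them has interior.
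\end{proof}

In particular there are no fixed points or periodic orbits. Let $H_x\subset T_xM$ be the orthogonal complement of $X(x)$. Fix $t_0\in(0,1/2)$ such that
\begin{equation}\label{eq:chart}
|\phi_t\Pi(x+w)-x|\ge c\,(|t|+|w|)\qquad\text{for }w\in H_x,\ \ |t|,|w|\le t_0 .
\end{equation}
For $T\ge1$, let $d_T>0$ be the smaller of $1$ and $\min\{|\phi_tx-x|: x\in M,\ t_0\le|t|\le2T\}$.

By unique ergodicity, for $\ell\ge1$ there is a least $W(\ell)\ge1$ with the following property: the average of any $1$-Lipschitz function over any orbit segment of length at least $W(\ell)$ is within $1/\ell$ of its integral. Testing on the functions $\max(r-|\cdot-y|,0)$ shows that every orbit segment of length $W(Cr^{-n-1})$ is $r$-dense.

\begin{lemma}\label{lem:rec}
In the smooth case there is $\tau>0$ such that $W(\ell)\le C\ell^\tau$ and $d_T\ge cT^{-\tau}$.
\end{lemma}

\begin{proof}
Let $s=s_X(1)$. A $1$-Lipschitz function of zero average is within $Cr$ of a smooth $f$ with $\|f\|_s\le Cr^{-s}$. The averages of $f$ over time $w$ are within $Cr^{-s}/w$ of $\int f\omega$. This gives the first bound.

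An orbit segment of length $|t|\le2T$ starting at $x$ misses some ball of radius $r=cT^{-1/(n-1)}$, by a volume count. Take $f\ge0$ supported in this ball, with $\int f\omega\ge cr^n$ and $\|f\|_s\le Cr^{-s}$. Integrating \eqref{eq:CE} along the segment gives
$$
c\,|t|\,r^n\le|Gf(\phi_tx)-Gf(x)|\le Cr^{-s}|\phi_tx-x| .\qedhere
$$
\end{proof}

\section{The first Betti number}

\noindent Write $\beta=\beta_1(M)$ and $e_k(\theta)=e^{2\pi ik\cdot\theta}$. The following theorem is proved in \cite{RH} in the smooth case. We recall the argument to cover the Gevrey case as well.

\begin{theorem}\label{thm:RH}
There is a fibration $p:M\to\T^\beta$ of class $\Cal E$, with connected fibers, which induces an isomorphism on $H^1(\cdot,\Z)$. It maps $X$ to a constant vector field $\alpha$ with rationally independent coordinates. In the smooth case $\alpha$ is Diophantine.
\end{theorem}

\begin{proof}
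Represent a basis of $H^1(M,\Z)$ by harmonic, hence analytic, forms $\tilde\eta_i$. The closed forms $\eta_i=\tilde\eta_i-dG(\tilde\eta_i(X))$ take constant values $\alpha_i$ on $X$, so they are invariant. By minimality, a linear combination of them which vanishes at one point vanishes everywhere, and is therefore trivial. Hence integrating the $\eta_i$ defines a submersion $p$. It is onto on fundamental groups, so its fibers are connected. Minimality gives $k\cdot\alpha\neq0$ for $k\ne0$. In the smooth case, the bound $|G(e_k\circ p)|_0\le C|k|^{s_X(0)}$ is a Diophantine condition.
\end{proof}

If $\beta=n$, then $p$ is a diffeomorphism of class $\Cal E$. So each conjugacy statement in the introduction amounts to the equality $\beta=n$.

\section{Growth of the transverse derivative}\label{sec:growth}

\noindent Let $A_t(x):H_x\to H_{\phi_tx}$ be $D\phi_t$ followed by the orthogonal projection. This is a cocycle. Since $\imath_X\omega$ is invariant, $C^{-1}\le|\det A_t|\le C$. Put
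$$
K(T)=\max\{\|A_t(x)\|:x\in M,\ |t|\le T\}.
$$

\begin{proposition}\label{prop:growth}
In the Gevrey case $K(T)$ is bounded. In the smooth case, \eqref{eq:loss} implies $K(T)=T^{o(1)}$ as $T\to\infty$.
\end{proposition}

Fix $T\ge1$ and write $K=K(T)$. We may assume that $K$ exceeds a large constant. This forces $n\ge3$.

\subsection{Two contracted directions}
After reversing time if necessary, $\|A_t(y)\|=K$ for some $y$ and $0<t\le T$. Choose $t_-\in(0,t)$ with $\|A_{t_-}(y)\|=K^{1/2}$, and set $x=\phi_{t_-}y$ and $t_+=t-t_-$. Then $A_{-t_-}(x)$ contracts some vector by the factor $K^{-1/2}$. Also $\|A_{t_+}(x)\|\ge K^{1/2}$, so by the determinant bound $A_{t_+}(x)$ contracts some vector by a factor at most $CK^{-1/2n}$. Since $K$ is large, $t_\pm\ge1$.

Choose unit vectors in these two directions with non-negative inner product. Let $\xi\in H_x$ be their unit bisector, and rescale them. We obtain $v_\pm\in H_x$ with
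$$
\xi\cdot v_\pm=1,\qquad|v_\pm|\le2,\qquad|A_{\pm t_\pm}(x)v_\pm|\le\gamma:=CK^{-1/2n}<1 .
$$
For small $z=(z_+,z_-)\in\R^2$ define
\begin{gather*}
w(z)=z_+v_++z_-v_-,\qquad q(z)=\Pi(x+w(z)),\\
t_\pm(z)=t_\pm+c_\pm z_\pm,\qquad q_\pm(z)=\phi_{\pm t_\pm(z)}q(z).
\end{gather*}
The constants $c_\pm$ are chosen to cancel the component of $\partial q_\pm/\partial z_\pm(0)$ along $X$. Then $|\partial q_\pm/\partial z_\pm(0)|\le\gamma$.

Given $m\ge2$, there is $B\ge1+2|c_+|+2|c_-|$ such that
\begin{equation}\label{eq:B}
\|D^iq_\pm(z)\|\le B^i\,i!^\kappa\qquad\text{for }|z|\le1/B,\ \ 1\le i\le m .
\end{equation}
In the Gevrey case $B$ depends on $T$ but not on $m$.

In the smooth case we can take $B=C_m(KT)^C$, with an exponent independent of $m$. Indeed, let $\eta$ be the $1$-form with kernel $H$ and $\eta(X)=1$. Since $\Cal L_X\eta$ vanishes on $X$, the derivative of $t\mapsto\eta(D\phi_tv)$ is at most $CK|v|$ for $|t|\le T+1$. So $\|D\phi_t\|\le K_1:=CTK$ in this range, and $|c_\pm|\le CK_1$. Differentiating the variational equation covariantly and using Duhamel's formula gives $\|D^i\phi_t\|\le C_iK_1^i(TK_1)^{i-1}$, by induction on $i$.

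\subsection{A wave packet}
For $\lambda\ge1$ let
$$
f=e^{\lambda S},\qquad S(y)=i\,\xi\cdot(y-x)-|y-x|^2,\qquad u=Gf .
$$
The function $S\circ\Pi$ is holomorphic on a fixed complex neighborhood of $\Cal U$, where its real part is at most $C|\operatorname{Im}y|$. Cauchy's estimate on polydiscs of radius $cj/(\lambda+j)$ gives
\begin{equation}\label{eq:f}
|f|_j\le\big(C(\lambda+j)\big)^j .
\end{equation}

\begin{lemma}\label{lem:main}
There is a constant $C_0$ with the following property. Suppose that
\begin{equation}\label{eq:lambda}
\lambda\ge C_0\,m^\kappa B^2T^2\gamma^{-2}d_T^{-4},
\end{equation}
and that $\|D^j(u\circ\Pi)\|\le E\,(C_1\lambda)^j$ at all points of $M$, for $0\le j\le m$. Then
\begin{equation}\label{eq:main}
\lambda^{-1/2}\le C\,E\,\big(2e^{3C_1}\gamma\big)^m .
\end{equation}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:CE} gives
\begin{equation}\label{eq:F}
\begin{aligned}
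F(z)&:=\int_{-t_-(z)}^{t_+(z)}f(\phi_tq(z))\,dt\\
&=u(q_+(z))-u(q_-(z))+\big(t_+(z)+t_-(z)\big)\int f\omega .
\end{aligned}
\end{equation}
Let $J_\pm$ be independent binomial random variables with parameters $(m,1/2)$, and let $z_\pm=\pi(J_\pm-m/2)/\lambda$. We estimate in two ways the quantity
$$
\Cal D=\mathbb E\big[(-1)^{J_++J_-}F(z)\big],
$$
which is a normalized finite difference of order $m$ in each variable. All points $z$ involved lie in the square $|z_\pm|\le2m/\lambda$. By \eqref{eq:lambda}, on this square \eqref{eq:B} applies, $t_0\le t_\pm(z)\le2T$, and $|q(z)-x|\le d_T/2$.

\smallskip
\emph{Lower bound.} The times $|t|\ge t_0$ contribute at most
$$
4Te^{-\lambda d_T^2/4}\le16T/(\lambda d_T^2)\le16\,(C_0\lambda)^{-1/2}
$$
to $F(z)$. For $|t|\le t_0$ write $S(\phi_t\Pi(x+w))=i\,\xi\cdot w+Q(t,w)$. Since $\xi\perp X(x)$, the function $Q$ vanishes to second order at the origin. By \eqref{eq:chart}, $\operatorname{Re}Q\le-c(t^2+|w|^2)$. Put
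$$
g(w)=\lambda^{1/2}\int_{-t_0}^{t_0}e^{\lambda Q(t,w)}\,dt .
$$
Differentiation under the integral gives $|\nabla g|\le C\lambda^{1/2}$. As $\lambda\to\infty$, $g(0)$ tends to $\int_\R e^{Q_{tt}(0,0)t^2/2}dt$ uniformly in $(x,\xi)$, so $|g(0)|\ge c$.

Now $e^{i\lambda\xi\cdot w(z)}=(-1)^{J_++J_--m}$ and $\mathbb E|w(z)|\le C\sqrt m/\lambda$. Therefore, if $C_0$ is large,
$$
\lambda^{1/2}|\Cal D|\ge|g(0)|-C(m/\lambda)^{1/2}-16\,C_0^{-1/2}\ge c/2 .
$$

\smallskip
\emph{Upper bound.} The last term of \eqref{eq:F} is a sum of functions of one variable, so it does not contribute to $\Cal D$. Fix $z_-$ and consider the curve $\Gamma(z_+)=q_+(z_+,z_-)$ in $M$. By \eqref{eq:B} and \eqref{eq:lambda}, $|\Gamma'|\le2\gamma$ on the square. By the Fa\`a di Bruno formula, $|(u\circ\Gamma)^{(m)}|$ is at most $E\,m!$ times the coefficient of $\zeta^m$ in $\exp(C_1\lambda\hat\Gamma(\zeta))$, where
$$
\hat\Gamma(\zeta)=2\gamma\zeta+\sum_{i=2}^mB^i\,i!^{\kappa-1}\zeta^i .
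$$
Take $\zeta=m/(\gamma\lambda)$. We have $i!\le m^{i-1}$ and $B\zeta m^{\kappa-1}\le\gamma/(2B)$, so $\hat\Gamma(\zeta)\le3\gamma\zeta=3m/\lambda$. All coefficients are non-negative, hence
$$
|(u\circ\Gamma)^{(m)}|\le E\,m!\,\zeta^{-m}e^{3C_1m}\le E\,(e^{3C_1}\gamma\lambda)^m .
$$
The expectation over $J_+$ is, up to sign, $2^{-m}$ times an $m$-th difference of step $\pi/\lambda$. So $u\circ q_+$ contributes at most $E(2e^{3C_1}\gamma)^m$ to $\Cal D$. The same holds for $u\circ q_-$, using the variable $z_-$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:growth}}
\emph{Smooth case.} Fix $m$ and let $\lambda$ be the right-hand side of \eqref{eq:lambda}. By Lemma \ref{lem:rec}, $\lambda\le C_m(KT)^D$ with $D$ independent of $m$. Let $\epsilon_m=\max(s_X(0),s_X(m)-m)$. By \eqref{eq:f} and interpolation between $C^0$ and $C^m$, we have $|u|_j\le C_m\lambda^{j+\epsilon_m}$ for $j\le m$. Lemma \ref{lem:main}, with $C_1=1$, gives
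\begin{equation}\label{eq:race}
K^{m/2n}\le C_m(KT)^{D(\epsilon_m+1/2)} .
\end{equation}
By \eqref{eq:loss}, $\epsilon_m/m\to0$ along a subsequence. Hence $K(T)=T^{o(1)}$.

\smallskip
\emph{Gevrey case.} Let $\lambda=k^\kappa$, where $k$ is a large integer. By \eqref{eq:f},
$$
\|f\|_{(h)}\le2\exp(Ckh^{-1/\kappa})\qquad\text{for all }h\ge h_0,
$$
where $h_0$ is a constant. Apply Proposition \ref{prop:green} first with $h=h_0$ and then with large $h$. We get
$$
|u|_k\le C_2^k\,k!^\kappa,\qquad|u|_0\le C_\varepsilon e^{\varepsilon k}\quad\text{for every }\varepsilon>0,
$$
with $C_2$ independent of $T$. Enlarge $C_2$ so that $\Cal U$ contains the $1/C_2$-neighborhood of $M$.

Let $y\in M$, let $v\in\R^N$ be a unit vector, and put $\ell=k^{1-\kappa}/C_2$. On $[-\ell,\ell]$ the function $t\mapsto u\circ\Pi(y+tv)$ is within $1$ of its Taylor polynomial $P$ of degree $k-1$. V.~A.~Markov's inequality for the coefficients of a polynomial states that $|P^{(j)}(0)|\le(k/\ell)^j\max_{[-\ell,\ell]}|P|$. Since $k/\ell=C_2\lambda$, polarization gives
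$$
\|D^j(u\circ\Pi)(y)\|\le(|u|_0+1)(C_1\lambda)^j\qquad(j<k),
$$
where $C_1=eC_2$ is independent of $T$.

Now let $m=\lfloor\delta k\rfloor$, with $\delta=\delta(T)\in(0,1)$ so small that \eqref{eq:lambda} holds. Letting $k\to\infty$ in \eqref{eq:main} gives $e^\varepsilon(2e^{3C_1}\gamma)^\delta\ge1$ for all $\varepsilon>0$. Thus $\gamma\ge e^{-3C_1}/2$, which bounds $K$ independently of $T$. \qed

\section{A time change}\label{sec:time}

\noindent In this section and the next we assume the hypotheses of Theorem \ref{thm:A} or Theorem \ref{thm:B}, and $T$ is large.

\begin{definition}
A positive function of $T$ is \emph{moderate} if it is bounded (in the Gevrey case), or at most $T^{o(1)}$ (in the smooth case).
\end{definition}

Moderate functions are closed under sums, products and composition with $W$. By Proposition \ref{prop:growth}, $K(4T^3)$ is moderate. The letter $\Lambda$ denotes moderate functions, which may change from line to line.

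\begin{proposition}\label{prop:time}
For every large $T$ there is a smooth function $b:M\to[1/4,4]$ such that the flow $\Psi_t$ of $X/b$ satisfies
$$
|\Psi_tx-\Psi_ty|\le L|x-y|+C/T\qquad(x,y\in M,\ \ 0\le t\le T/4),
$$
with $L$ moderate. If $\beta\ge1$ one can take $b=1$.
\end{proposition}

If $\beta\ge1$, the form $\eta_1/\alpha_1$ from Theorem \ref{thm:RH} is invariant and equals $1$ on $X$. So $\|D\phi_t\|\le CK(T)$ for $|t|\le T$, and we are done. In general, nearby orbits stay close but may be traversed at different speeds. We correct this by averaging the speed over nearby orbits.

\subsection{Holonomy}
Let $\Sigma_x(r)=\{\Pi(x+w):w\in H_x,\ |w|<r\}$. For a small $r_0$ these discs are transverse to $X$, and $Z=\{(x,y):y\in\Sigma_x(r_0)\}$ is a hypersurface of $M\times M$. There is a unique smooth function $j$ on $Z$ such that $(X(x),j(x,y)X(y))$ is tangent to $Z$. It satisfies $|j-1|\le C|x-y|\le1/2$. The local flow of this vector field has the form
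$$
\Phi_t(x,y)=(\phi_tx,h_{t,x}y),\qquad h_{t,x}y=\phi_{\theta(t,x,y)}y,\qquad\theta=\int_0^tj\circ\Phi_s\,ds .
$$
The holonomy maps $h_{t,x}$ preserve the measures $\nu_x$ induced by $\imath_X\omega$ on the discs. The derivative of $h_{t,x}$ at $y$ is $A_\theta(y)$, up to uniformly bounded identifications. Hence there is a moderate $K_*\ge1$ such that, for $|t|\le2T^3$ and $r\le r_0/K_*$, the map $h_{t,x}$ is defined on $\Sigma_x(r)$ and sends it into $\Sigma_{\phi_tx}(K_*r)$.

Put $\rho=r_0/(10K_*)$. For a function $a$ on $M$ and $d\le3\rho$, define
\begin{gather*}
R_a(t,x,y)=\int_0^{\theta(t,x,y)}a(\phi_sy)\,ds,\qquad R_a(t,x)=R_a(t,x,x),\\
\Omega_d(a)=\sup\{|R_a(t,x,y)-R_a(t,x)|:x\in M,\ y\in\Sigma_x(d),\ 0\le t\le T\}.
\end{gather*}
Let $\Cal A$ be the set of smooth functions $a$ with $1/2\le a\le2$ and $|Xa|\le1$. All estimates below are uniform in $a\in\Cal A$.

\begin{lemma}\label{lem:order}
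If $d\le\rho$ and $1/d$ is moderate, then $\Omega_{3\rho}(a)\le\Omega_d(a)+\Lambda$.
\end{lemma}

\begin{proof}
Every orbit segment of a suitable moderate length $W_1$ crosses every disc $\Sigma_z(\min(d,\rho/K_*))$, $z\in M$. Let $\Sigma=\Sigma_x(3\rho)$ and $y\in\Sigma$. Choose $s\in(0,W_1]$ with $y_1=\phi_sy\in\Sigma_x(d)$.

Consider the sets of visit times $V_t=\{\sigma\in\R:\phi_\sigma y\in h_{t,x}\Sigma\}$. Since $h_{t,x}$ is injective and there are no periodic orbits, the map
$$
g_t(\sigma)=\sigma+\theta(t,x,\phi_\sigma y)
$$
is a bijection $V_0\to V_t$. It depends continuously on $t$ and $g_0$ is the identity, so it preserves the order.

The set $V_0$ has at most $CW_1$ points in $[0,s]$. The gaps of $V_t$ are at most $W_1$, because $h_{t,x}\Sigma\supset\Sigma_{\phi_tx}(\rho/K_*)$. Hence $0\le g_t(s)-g_t(0)\le CW_1^2$.

Now $R_a(t,x,y)$ and $R_a(t,x,y_1)$ are the integrals of $a(\phi_\sigma y)$ over $[0,g_t(0)]$ and over $[s,g_t(s)]$. They therefore differ by at most $CW_1^2$.
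\end{proof}

\subsection{Averaging}
Choose a smooth function $\chi_0\ge0$ on $Z$, with moderate $C^1$ norm, such that each $\chi_0(x,\cdot)$ is a probability density for $\nu_x$ supported in $\Sigma_x(\rho/K_*)$. For $|t|\le2T^3$, the function $\chi_0\circ\Phi_t(x,\cdot)$, extended by zero, is a probability density supported in $\Sigma_x(\rho)$. Define
$$
\chi=T^{-3}\int_0^{T^3}\chi_0\circ\Phi_t\,dt,\qquad Pa(x)=\int\chi(x,y)\,j(x,y)\,a(y)\,d\nu_x(y).
$$
For $a\in\Cal A$, the function $Pa$ is smooth and takes values in $[1/4,4]$.

\begin{lemma}\label{lem:smooth}
The Lipschitz constant of $Pa$ is moderate. Moreover, with $\Lambda$ independent of $d$,
\begin{equation}\label{eq:smooth}
\Omega_d(Pa)\le\Lambda d\,\big(\Omega_{3\rho}(a)+1\big)+C/T\qquad(0<d\le\rho).
\end{equation}
\end{lemma}

\begin{proof}
For $0\le s\le2T$, the functions $\chi\circ\Phi_s(x,\cdot)$ and $\chi(x,\cdot)$ differ by at most $2s/T^3$ in $L^1(\nu_x)$. Since holonomy preserves the measures, it follows that
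\begin{equation}\label{eq:avg}
R_{Pa}(t,x)=\int\chi(x,y)R_a(t,x,y)\,d\nu_x(y)+O(1/T)\qquad(0\le t\le2T).
\end{equation}

Let $x'\in\Sigma_x(d)$ and write $t'=\theta(t,x,x')$, so that $dt'/dt=1+O(K_*d)$. For $y\in\Sigma_x(3\rho)$, let $y'\in\Sigma_{x'}(r_0)$ be the point on the local orbit of $y$; it is reached in time $O(d)$. The map $y\mapsto y'$ preserves the measures, and its image contains $\Sigma_{x'}(\rho)$.

By continuity in $t$, the point $h_{t',x'}y'$ lies on the local orbit of $h_{t,x}y$, and it is reached from it in time $O(K_*d)$. In particular, $\Phi_{t'}(x',y')$ is $O(K_*d)$-close to $\Phi_t(x,y)$. Changing variables from $t'$ to $t$ in the integral defining $\chi(x',y')$, we obtain
\begin{equation}\label{eq:compare}
|\chi(x',y')-\chi(x,y)|\le\Lambda d,\qquad|R_a(t',x',y')-R_a(t,x,y)|\le CK_*d .
\end{equation}
Since $|Xa|\le1$, the first bound gives $|Pa(x')-Pa(x)|\le\Lambda d$. The derivative of $\chi ja$ along $\Phi$ is moderate, so $|XPa|\le\Lambda$. This proves the Lipschitz estimate.

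Finally, $R_{Pa}(t,x,x')=R_{Pa}(t',x')$. Apply \eqref{eq:avg} at $x$ and at $x'$, and use the second bound of \eqref{eq:compare}. As both kernels have mass $1$, the difference $R_{Pa}(t,x,x')-R_{Pa}(t,x)$ equals
$$
\int\big(\chi(x',y')-\chi(x,y)\big)\big(R_a(t,x,y)-R_a(t,x)\big)\,d\nu_x(y)+O(K_*d+1/T).
$$
The first bound of \eqref{eq:compare} now gives \eqref{eq:smooth}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:time}}
Since $Pa$ has a moderate Lipschitz constant, there is a moderate $w\ge32$ such that
$$
a^+=\Big(\int Pa\,\omega\Big)^{-1}\frac1w\int_0^wPa\circ\phi_s\,ds
$$
belongs to $\Cal A$ for every $a\in\Cal A$. Time averaging changes integrals along orbit segments by $O(w)$. So $\Omega_d(a^+)\le4\Omega_d(Pa)+Cw$.

Choose $d\le\rho$, with $1/d$ moderate, so that the factor $\Lambda d$ in \eqref{eq:smooth} is at most $1/8$. Lemmas \ref{lem:order} and \ref{lem:smooth} give
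$$
\Omega_{3\rho}(a^+)\le\tfrac12\,\Omega_{3\rho}(a)+\Lambda .
$$
Iterating the map $a\mapsto a^+$ from $a=1$, we find $a\in\Cal A$ with $\Omega_{3\rho}(a)$ moderate. Let $b=Pa$. By \eqref{eq:smooth}, $\Omega_d(b)\le\Lambda d+C/T$ for all $d\le\rho$.

Let $0\le s\le T/4$ and $y\in\Sigma_x(d)$. Then $\Psi_sx=\phi_tx$, where $t\le T$ and $R_b(t,x)=s$. Also $h_{t,x}y=\Psi_{s'}y$ with $|s'-s|\le\Omega_d(b)$. Hence $|\Psi_sx-\Psi_sy|\le\Lambda d+C/T$.

An arbitrary point $y$ with $|x-y|\le c\rho$ reaches $\Sigma_x(C|x-y|)$ in time $O(|x-y|)$, so the estimate extends to it. If $|x-y|\ge c\rho$ the estimate is trivial, since $1/\rho$ is moderate. \qed

\section{The analytic and the tame case}\label{sec:proof}

\noindent We now prove Theorems \ref{thm:A} and \ref{thm:B}. Suppose that $\beta<n$. Let $\Psi$ and $L\geq 1$ be given by Proposition \ref{prop:time}, applied with $4T$ in place of $T$ and with $b=1$ if $\beta\ge1$. The flow $\Psi$ preserves the probability measure $\mu$ proportional to $b\,\omega$. The functions $e_k\circ p$, $k\in\Z^\beta$, are eigenfunctions of $\Psi$; when $\beta=0$ this family consists of the constant $1$.

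Choose a smooth function $f$ with $\|f\|_{L^2(\mu)}=1$ and $\|f\|_1\le C$ which is orthogonal to all the $e_k\circ p$. If $\beta\ge1$, take a fixed function with zero averages on the fibers of $p$. If $\beta=0$, center and normalize a fixed non-constant function. Put $f_t=f\circ\Psi_t$ and
$$
F_E=\frac1T\int_0^Te^{-iEt}f_t\,dt\qquad(E\in\R).
$$
Each $F_E$ is orthogonal to all the $e_k\circ p$. We will contradict this for a suitable $E$.

\subsection{A large approximate eigenfunction}
Partition $M$ into $m\le CL^n$ sets of diameter at most $c/L$. For small $c$ and large $T$, each $f_t$ with $0\le t\le T$ oscillates by at most $1/2$ on each set. So if $\Cal P$ is the conditional expectation with respect to the partition, then $\|\Cal Pf_t\|_{L^2}^2\ge3/4$.

The operator $\Cal Q=T^{-1}\int_0^T\langle\cdot,f_t\rangle f_t\,dt$ therefore satisfies $\operatorname{tr}(\Cal P\Cal Q)\ge3/4$. Since $\Cal P$ has rank at most $m$, the Cauchy-Schwarz inequality gives $\operatorname{tr}\Cal Q^2\ge1/(2m)$. If $\sigma_f$ is the spectral measure of $f$, then
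$$
\operatorname{tr}\Cal Q^2=\frac1{T^2}\int_0^T\!\!\int_0^T|\langle f_t,f_s\rangle|^2\,dt\,ds=\int\|F_E\|_{L^2}^2\,d\sigma_f(E).
$$
As $\sigma_f$ is a probability measure, there is $E$ such that $F=F_E$ has maximum modulus $A=|F(x_0)|$ with $1/A$ moderate. Moreover
\begin{equation}\label{eq:quasi}
|F(x)-F(y)|\le CL|x-y|+C/T,\qquad|F\circ\Psi_t-e^{iEt}F|\le C|t|/T .
\end{equation}

\subsection{Its homotopy class}
Let $r=cA/L$, so that $1/r$ is moderate. By \eqref{eq:quasi}, for small $c$ and large $T$ the function $F$ oscillates by at most $A/20$ on balls of radius $r$. An orbit segment of $x_0$ of moderate length is $r$-dense, and along it $|F|=A+O(\Lambda/T)$. Hence $|F|\ge9A/10$ everywhere.

Thus $F$ defines a class in $H^1(M,\Z)$, and by Theorem \ref{thm:RH} we can write
$$
F=(e_k\circ p)\,\tilde F,\qquad\tilde F=e^g,
$$
with $k\in\Z^\beta$ and $g:M\to\C$ smooth. The winding number of $F$ along a fixed loop is $O(1/r)$, so $|k|\le C/r$. Consequently $\tilde F$ oscillates by at most $A/10$ on balls of radius $cr$.

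Let $Y=X/b$ and $E'=E-2\pi k\cdot\alpha$. By \eqref{eq:quasi}, $|Y\tilde F-iE'\tilde F|\le C/T$, that is, $|Yg-iE'|\le C/(AT)$. Since $\int Yg\,d\mu=0$, we get $|E'|\le C/(AT)$, and so $|Y\tilde F|\le C/T$.

An orbit segment of $x_0$ of moderate length is $cr$-dense. So for large $T$ we have $|\tilde F-\tilde F(x_0)|\le A/2$ on all of $M$. Therefore
$$
\langle F,e_k\circ p\rangle=\int\tilde F\,d\mu\ne0,
$$
a contradiction. Hence $\beta=n$, and both theorems follow from Theorem \ref{thm:RH}. \qed

\section{The case $\beta_1(M)\ge n-2$}\label{sec:large}

\noindent In this section $X$ is an arbitrary smooth (CF) vector field. We first show that a long orbit segment is determined by its endpoints.

\begin{proposition}\label{prop:ends}
There is $D>0$ such that, for large $T$, the bounds $|x-y|\le T^{-D}$ and $|\phi_Tx-\phi_Ty|\le T^{-D}$ imply $|\phi_tx-\phi_ty|\le1/T$ for all $t\in[0,T]$.
\end{proposition}

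\begin{proof}
Let $r=T^{-\tau-3}$ and $s=s_X(1)$. By \eqref{eq:CE}, the integrals of a smooth function $f$ over the two orbit segments differ by at most $CT^{-D}\|f\|_s$. If some $\phi_ty$ were farther than $r$ from the segment of $x$, a bump function at that point would give $cr\le CT^{-D}r^{-s}$. This is false for large $D$. So there are $\sigma(t)\in[0,T]$ with $|\phi_ty-\phi_{\sigma(t)}x|\le r$ and $\sigma(0)=0$.

If $|t'-t|\le1$, the points $\phi_{\sigma(t')}x$ and $\phi_{\sigma(t)+t'-t}x$ are $Cr$-close. Since $Cr<d_T$, the two times differ by less than $t_0$, hence by at most $Cr$ by \eqref{eq:chart}. Summing over unit steps gives $|\sigma(t)-t|\le CrT$, and the claim follows.
\end{proof}

Consider the sets $U\cap\phi_{-T}U'$, where $U$ and $U'$ range over a cover by open balls of diameter $T^{-D}$. They show that
\begin{equation}\label{eq:cover}
\begin{gathered}
\text{$M$ is covered by at most $CT^{2nD}$ open sets, each of whose}\\
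\text{images under $\phi_t$, $0\le t\le T$, has diameter at most $1/T$.}
\end{gathered}
\end{equation}
In particular the topological entropy is zero. It remains to exclude $\beta=n-1$ and $\beta=n-2$. Let $\partial_i$ be the coordinate vector fields on $\T^\beta$.

\subsection{$\beta_1(M)=n-1$}\label{sec:codim1}
This case is known \cite{Sa}, and the argument of \cite[\S5.1]{Fo} applies. Define the vertical vector field $Y_0$ by $\imath_{Y_0}\omega=p^*(d\theta_1\wedge\dots\wedge d\theta_\beta)$. It commutes with $X$, so its period is constant and it generates a free circle action.

Take $Y_0$-invariant lifts $Y_i$ of the $\partial_i$. Then $[X,Y_i]=f_iY_0$, where $f_i$ is a function on the base. Subtracting $(Gf_i)Y_0$ from $Y_i$, we may assume that $f_i$ is constant. The vertical fields $[Y_i,Y_j]$ and $X-\sum\alpha_iY_i$ now have the form $gY_0$ with $Xg$ constant, so $g$ is constant.

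Thus $X$ generates a nilflow. A minimal nilflow on a nilmanifold other than a torus has infinitely many independent invariant distributions \cite{FF}, and so it is not (CF). Hence $M$ is a torus, which contradicts $\beta=n-1$.

\subsection{$\beta_1(M)=n-2$}
Since $S^2$ carries no minimal flow, $\beta\ge1$. The fibers of $p$ are closed oriented surfaces. They carry invariant area forms $\sigma$, defined by $\omega=p^*(d\theta_1\wedge\dots\wedge d\theta_\beta)\wedge\sigma$. Their total area is constant, because $p_*\omega$ is the Haar measure.

Let $S=p^{-1}(0)$. The first real cohomology groups of the fibers form a flat bundle $V$ over $\T^\beta$. Denote its connection by $\nabla$ and its monodromy by $\varrho:\Z^\beta\to\operatorname{Aut}H^1(S,\Z)$.

\begin{lemma}\label{lem:nofix}
The monodromy has no non-zero fixed vector.
\end{lemma}

\begin{proof}
Otherwise it fixes a primitive integer class. Represent this class by a smooth family $\zeta$ of closed $1$-forms on the fibers. Then $\Cal L_X\zeta$ is the fiberwise differential of some $h\in C^\infty(M)$. Subtracting the fiberwise differential of $Gh$ makes $\zeta$ invariant. By minimality, $\zeta$ has no zeros.

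The level curves of its circle-valued primitives are then the fibers of a circle fibration $M\to M'$. Here $M'$ is an oriented circle bundle over $\T^\beta$, and $X$ projects to $M'$. The projection of a (CF) vector field under a fibration is (CF) \cite[Prop.~1.3]{RH}. Since $\beta_1(M')\ge\dim M'-1$, \S\ref{sec:codim1} shows that $M'$ is a torus. Then $\beta\ge n-1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:twisted}
The operator $\nabla_\alpha$ is bijective on the smooth sections of $V$.
\end{lemma}

\begin{proof}
We first bound the monodromy by a chain argument due to Manning \cite{Man}. Take a short arc in $S$. By \eqref{eq:cover} and connectedness, its endpoints are joined by a chain of at most $CT^{2nD}$ points of the arc, in which consecutive points stay $1/T$-close up to time $T$. The image under $\phi_T$ of the subarc between two consecutive points is homotopic, in its fiber and with fixed endpoints, to a short geodesic. So $\phi_T$ sends any fixed loop of $S$ to a loop homotopic in its fiber to one of length $O(T^{2nD})$. It follows that $\|\varrho(k)\|$ grows at most polynomially for $k$ at bounded distance from the line $\R\alpha$.

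Triangularize the commuting matrices $\varrho(k)$, and let $\chi_i$ be the diagonal characters. Extend $k\mapsto(\log|\chi_i(k)|)_i$ to a linear map $l$ on $\R^\beta$. The growth bound gives $l(\alpha)=0$. The group $l(\Z^\beta)$ is discrete, since only finitely many monic integer polynomials of a given degree have all their roots in a given disc. Hence $\ker l$ is a rational subspace. It contains $\alpha$, so $l=0$. By Kronecker's theorem the $\chi_i$ have finite order, and by Lemma \ref{lem:nofix} none of them is trivial.

Thus $V\otimes\C$ has a flat filtration whose quotients are line bundles with non-trivial finite holonomy. Sections of such a line bundle are Fourier series with frequencies in $k_0+\Z^\beta$, for some $k_0\in\Q^\beta\setminus\Z^\beta$. As $\alpha$ is Diophantine, $\nabla_\alpha$ is bijective on each quotient, and hence on $V$.
\end{proof}

Let $\mathfrak V$ be the space of smooth, vertical, divergence-free vector fields. The map $Y\mapsto[\imath_Y\sigma]$ sends $\mathfrak V$ onto the space of sections of $V$. Its kernel consists of the fiberwise Hamiltonian fields, and is identified with $C^\infty(M)/p^*C^\infty(\T^\beta)$.

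The operator $\Cal L_X$ acts on the sections of $V$ as $\nabla_\alpha$. It acts on the kernel as $X$, and this action is bijective because both $X$ and $\alpha$ are (CF). By Lemma \ref{lem:twisted}, $\Cal L_X$ is therefore bijective on $\mathfrak V$.

The divergence of any lift of $\partial_i$ has zero averages on the fibers. Correcting by a vertical field, we get a divergence-free lift $Y_i$. Then $[X,Y_i]\in\mathfrak V$, and after adding an element of $\mathfrak V$ to $Y_i$ we have $[X,Y_i]=0$. The fields $[Y_i,Y_j]$ and $X-\sum\alpha_iY_i$ lie in $\mathfrak V$ and commute with $X$, so they vanish.

The flow of $X$ is thus part of an action of $\R^\beta$, and the subgroup $\Z^\beta$ acts minimally on $S$. Since this group is abelian, any element with a fixed point in $S$ acts trivially on $S$. There are two cases.

\begin{enumerate}
\item $S$ is not a torus. Every homeomorphism of $S$ then has a periodic point \cite{Fu}. So $\Z^\beta$ acts through a finite group, which contradicts minimality.
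\item $S$ is a torus. By Lemma \ref{lem:nofix}, some element acts on $H^1(S,\R)$ with eigenvalues $\chi,\chi^{-1}\ne1$. Its Lefschetz number $(1-\chi)(1-\chi^{-1})$ is non-zero. So it has a fixed point and must be the identity, which contradicts $\chi\neq1$.
\end{enumerate}

This excludes $\beta=n-2$.

Finally, let $n=4$. The Euler characteristic of $M$ vanishes, so $\beta_2(M)=2\beta-2$ and $\beta\ge1$. The only case left is $\beta=1$, $\beta_2(M)=0$, in which $M$ has the rational homology of $S^1\times S^3$. Theorem \ref{thm:C} is proved. \qed

\section{Some open questions}

\noindent The hypothesis \eqref{eq:loss} enters only through \eqref{eq:race}. That inequality gives no information when the loss of derivatives is a large multiple of the order. By Theorem \ref{thm:B}, the following problem is equivalent to the full $C^\infty$ conjecture.

\begin{problem}
Prove that $\liminf_{r\to\infty}s_X(r)/r=1$ for every smooth (CF) vector field.
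\end{problem}

Sections \ref{sec:time} and \ref{sec:proof} show that it would be enough to prove $K(T)=T^{o(1)}$. By Theorems \ref{thm:C} and \ref{thm:RH}, a counterexample in dimension $4$ would be the suspension of a diffeomorphism of a $3$-manifold. The first case to consider is the following.

\begin{problem}
Prove that there is no smooth (CF) diffeomorphism of $S^3$.
\end{problem}

\begin{thebibliography}{AFK}

\bibitem[AFK]{AFK} A.~Avila, B.~Fayad, A.~Kocsard, \emph{On manifolds supporting distributionally uniquely ergodic diffeomorphisms}, J. Differential Geom. 99 (2015).

\bibitem[Ca]{Ca} Y.~Carri\`ere, \emph{Flots riemanniens}, Ast\'erisque 116 (1984).

\bibitem[CC]{CC} W.~Chen, M.~Y.~Chi, \emph{Hypoelliptic vector fields and almost periodic motions on the torus $T^n$}, Comm. Partial Differential Equations 25 (2000).

\bibitem[DH]{DH} J.~J.~Duistermaat, L.~H\"ormander, \emph{Fourier integral operators II}, Acta Math. 128 (1972).

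\bibitem[Fe]{Fe} S.~Ferenczi, \emph{Measure-theoretic complexity of ergodic systems}, Israel J. Math. 100 (1997).

\bibitem[FF]{FF} L.~Flaminio, G.~Forni, \emph{On the cohomological equation for nilflows}, J. Mod. Dyn. 1 (2007).

\bibitem[FFR]{FFR} L.~Flaminio, G.~Forni, F.~Rodriguez Hertz, \emph{Invariant distributions for homogeneous flows and affine transformations}, J. Mod. Dyn. 10 (2016).

\bibitem[Fo]{Fo} G.~Forni, \emph{On the Greenfield-Wallach and Katok conjectures in dimension three}, Contemp. Math. 469 (2008); arXiv:0706.3981.

\bibitem[Fu]{Fu} F.~B.~Fuller, \emph{The existence of periodic points}, Ann. of Math. 57 (1953).

\bibitem[Gr]{Gr} S.~J.~Greenfield, \emph{Hypoelliptic vector fields and continued fractions}, Proc. Amer. Math. Soc. 31 (1972).

\bibitem[GW]{GW} S.~J.~Greenfield, N.~R.~Wallach, \emph{Globally hypoelliptic vector fields}, Topology 12 (1973).

\bibitem[Hu]{Hu} S.~Hurder, \emph{Problems on rigidity of group actions and cocycles}, Ergodic Theory Dynam. Systems 5 (1985).

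\bibitem[Ka]{Ka} A.~Katok, \emph{Cocycles, cohomology and combinatorial constructions in ergodic theory}, Proc. Sympos. Pure Math. 69 (2001).

\bibitem[KK]{KK} A.~Katok, A.~Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996).

\bibitem[Ko]{Ko} A.~Kocsard, \emph{Toward the classification of cohomology-free vector fields}, Ph.D. thesis (2007); arXiv:0706.4053.

\bibitem[Kom]{Kom} H.~Komatsu, \emph{Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A 56 (1980).

\bibitem[Man]{Man} A.~Manning, \emph{Topological entropy and the first homology group}, Lecture Notes in Math. 468 (1975).

\bibitem[Mat]{Mat} S.~Matsumoto, \emph{The parameter rigid flows on orientable $3$-manifolds}, Contemp. Math. 498 (2009).

\bibitem[RH]{RH} F.~Rodriguez Hertz, J.~Rodriguez Hertz, \emph{Cohomology free systems and the first Betti number}, Discrete Contin. Dyn. Syst. 15 (2006).

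\bibitem[Sa]{Sa} S.~Sandfeldt, \emph{Classification of abelian actions with globally hypoelliptic orbitwise laplacian I: The Greenfield-Wallach conjecture on nilmanifolds}, arXiv:2409.15646.

\bibitem[Ta]{Ta} C.~H.~Taubes, \emph{The Seiberg-Witten equations and the Weinstein conjecture}, Geom. Topol. 11 (2007).

\end{thebibliography}

\end{document}
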